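\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\as}{\mathrm{as}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\C}{\mathcal C}

\begin{document}

\title{A characterization of the convex bodies with maximal affine surface area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every convex body in $\R^n$ has a convex subset of largest affine surface area. We determine, in every dimension, which bodies arise in this way. They are exactly the Hausdorff limits of smooth bodies of positive affine mean curvature. Equivalently, they are the bodies whose affine normal flow sweeps out a convex set in space-time.

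For a smooth body $K$ we show that $\as(L)<\as(K)$ holds for all convex bodies $L\subsetneq K$ if and only if the affine mean curvature of $K$ is nonnegative. This is the optimal form of Winternitz's monotonicity theorem. It was known for bodies of elliptic type, which form a strictly smaller class when $n\ge 3$. The main tool is an affine invariant argument of Aleksandrov--Bakelman--Pucci type.
\end{abstract}

\section{Introduction}

John's theorem \cite{John} singles out in a convex body $K\subseteq\R^n$ an ellipsoid of largest volume. If one maximizes the affine surface area $\as=\as_1$ instead, and admits all convex subsets as competitors, one arrives at the inner maximal affine surface area
\[
IS_1(K)=\sup_{L\subseteq K}\as(L)
\]
studied by Giladi, Huang, Sch\"utt and Werner \cite{GHSW}. The supremum is attained, and we call a body that attains it an \emph{extremal body of} $K$. In John's problem the shape of the solution is prescribed. Here it is the main unknown.

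We call $K$ \emph{maximal} if $IS_1(K)=\as(K)$. An extremal body is maximal, and a maximal body is an extremal body of itself. So to ask which shapes can be extremal is to ask when $L\subseteq K$ forces $\as(L)\le\as(K)$.

This question goes back to Winternitz, who showed that ellipses are maximal, see \cite{Blaschke}. The result was extended to bodies of elliptic type in all dimensions by Leichtwei\ss{} \cite{Leichtweiss} and Lutwak \cite{Lutwak}, and Schneider \cite{Schneider14} settled the equality case. In the plane, B\'ar\'any \cite{Barany97} proved that the extremal body is unique and is the limit shape of the convex lattice polygons in $K$. B\'ar\'any and Prodromou \cite{BP} showed that the maximal planar bodies are exactly those of elliptic type.

Much less is known for $n\ge3$, see \cite{BaranyICM, SW}. Sheng, Trudinger and Wang \cite{STW} proved regularity results for extremal bodies in $\R^3$. The results of \cite{GHSW}, and their extensions in \cite{Hoehner, EW}, estimate the size of the supremum but do not describe the bodies that realize it.

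We give this description in all dimensions. It involves the affine mean curvature $H_K$ and the affine normal flow $(K_t)$, both recalled in Section \ref{sec:back}. Throughout, ``smooth'' means of class $C^\infty_+$.

\medskip
\noindent{\bf Theorem \ref{thm:char}.}
{\em For an arbitrary convex body $K\subseteq\R^n$, $n\geq 2$, the following are equivalent.

(i) $K$ is maximal.

(ii) $K$ is a Hausdorff limit of smooth bodies of positive affine mean curvature.

(iii) The set $\{(x,t): x\in K_t\}\subseteq\R^{n+1}$ is convex.}

\medskip
\noindent
For smooth $K$ the condition is $H_K\ge0$, and then $K$ is its own unique extremal body (Theorem \ref{thm:smooth}). Elliptic type requires all $n-1$ affine principal curvatures to be nonnegative. Thus only their sum matters, and the planar characterization fails for every $n\ge3$ (Proposition \ref{prop:example}).

The necessity of $H_K\ge0$ for smooth $K$ is just the first variation formula. The difficulty with sufficiency is that the two usual tools do not apply. The proof for elliptic type uses monotonicity of mixed volumes and needs all affine principal curvatures to be nonnegative. The concavity of affine area, used by Calabi \cite{Calabi} and by Trudinger and Wang \cite{TW}, concerns graphs over a common domain.

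We proceed as follows. At each point of $\partial K$ we inflate a quadric, tangent to $\partial K$ and $n$ times as curved, until it meets $L$. The resulting map covers $\partial L$, and it does not increase affine area where $H_K\ge0$. The scheme of covering by a contact set and then using the arithmetic-geometric mean inequality is that of Aleksandrov, Bakelman and Pucci, as in the isoperimetric proofs of Cabr\'e \cite{Cabre} and Brendle \cite{Brendle}. The new ingredient is the function \eqref{Phi} to which it is applied. The same argument works for $L\supseteq K$. Combined with a Monge--Amp\`ere obstacle problem, this outer version gives necessity without any regularity assumption.

We do not prove that an arbitrary $K$ has only one extremal body, a question raised in \cite{BaranyICM}. Our comparison requires the two bodies to be nested.

\section{Background and definitions}\label{sec:back}

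We fix $n\ge2$ and put
\[
m=n-1,\qquad \theta=\frac{n}{n+1}.
\]
We write $|K|$ for the volume of a convex body $K$, $h_K$ for its support function and $S_K$ for its surface area measure. Integration over $\S^{n-1}$ is denoted by $du$. General references are \cite{SchneiderBook} and \cite{NS}.

For a function $\varphi$ on $\S^{n-1}$ let $W[\varphi]=\bar\nabla^2\varphi+\varphi I$, where $\bar\nabla$ is the covariant derivative of the round sphere. The matrix $W_K=W[h_K]$ exists almost everywhere, and $f_K=\det W_K$ is the density of the absolutely continuous part of $S_K$. With $\kappa$ the generalized Gauss curvature, one has \cite{Hug}
\[
\as(K)=\int_{\partial K}\kappa^{\frac1{n+1}}\,d\mu=\int_{\S^{n-1}}f_K^{\theta}\,du .
\]
We put $dA_K=f_K^\theta\,du$. Affine surface area is translation invariant, homogeneous of degree $m\theta$, and upper semicontinuous \cite{Lutwak}. Note that $f_K=f_L$ almost everywhere on $\{h_K=h_L\}$. By Minkowski's determinant inequality,
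\begin{equation}\label{super}
f_{K+L}^{1/m}\ge f_K^{1/m}+f_L^{1/m}\quad\text{a.e.}
\end{equation}
We say that $K$ is \emph{smooth on} an open set $U\subseteq\S^{n-1}$ if $h_K$ is $C^\infty$ and $W_K>0$ on $U$. It is \emph{smooth} if this holds with $U=\S^{n-1}$.

\medskip
\noindent{\bf Approximation.}
Let $\beta_k$ be smooth probability densities on $SO(n)$ whose supports shrink to the identity. The functions $\int h_K(\vartheta u)\beta_k(\vartheta)\,d\vartheta+\frac1k$ are the support functions of smooth bodies $K^{(k)}\to K$. The singular part of the distributional Hessian of a convex function is nonnegative, and $\det^{1/m}$ is concave. Hence, for all $u$,
\begin{equation}\label{moll}
f_{K^{(k)}}(u)^{1/m}\ge\int f_K(\vartheta u)^{1/m}\beta_k(\vartheta)\,d\vartheta .
\end{equation}
The right side converges to $f_K^{1/m}$ in $L^1$. After passing to a subsequence and using Fatou's lemma,
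\begin{equation}\label{approx}
\liminf_k f_{K^{(k)}}\ge f_K\ \text{ a.e.},\qquad \liminf_k\as(K^{(k)})\ge\as(K).
\end{equation}
Dilating by factors that tend to $1$, we can keep \eqref{approx} and arrange either that all $K^{(k)}$ lie in the interior of $K$, or that they all contain $K$.

\medskip
\noindent{\bf Affine mean curvature.}
Let $K$ be smooth on $U$. On $U$ we put
\begin{equation}\label{H}
g_K=f_K^{-\frac1{n+1}},\qquad H_K=\frac1m\tr\big(W_K^{-1}W[g_K]\big).
\end{equation}
The eigenvalues of $W_K^{-1}W[g_K]$ are the affine principal curvatures, and $H_K$ is the affine mean curvature. A smooth $K$ is of \emph{elliptic type} if $g_K$ is a support function, that is, if $W[g_K]\ge0$.

Dropping the index $K$, the boundary point with normal $u$, the outer affine normal and the conormal are
\[
x=\bar\nabla h+hu,\qquad \xi=\bar\nabla g+gu,\qquad \nu=u/g .
\]
They satisfy $\langle\nu,dx\rangle=0$, $\langle\nu,\xi\rangle=1$ and $\langle d\nu,\xi\rangle=0$. The Blaschke metric is $G=\langle d\nu,dx\rangle=W/g$. Its volume element is $dA_K$. Through $dx$ we also regard $G$ as a scalar product on the tangent plane $u^\perp$ of $\partial K$. If $e_1,\dots,e_m$ is a $G$-orthonormal basis of this plane, then $|\det(e_1,\dots,e_m,\xi)|=1$.

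The symbols $\nabla$, $\Hess$, $\Delta$, and norms of tangent vectors, refer to $G$. Since the cofactor matrix of $W$ is divergence free,
\begin{equation}\label{Lap}
\Delta\varphi=\tr\Big(W^{-1}\big(W[g\varphi]-\varphi W[g]\big)\Big).
\end{equation}
From this one gets the classical identities
\begin{equation}\label{structure}
\Delta x=-m\,\xi,\qquad \Delta\nu=-mH\nu .
\end{equation}
For a smooth body we have
\begin{equation}\label{somewhere}
\max H_K>0 .
\end{equation}
Indeed, place the origin in the interior of $K$. At a point where $g/h$ takes its minimum $c>0$, we have $W[g]\ge cW$.

\medskip
\noindent{\bf The Monge--Amp\`ere equation.}
Restrict $h_K$ to a tangent hyperplane of $\S^{n-1}$. In this chart $S_K$ is, up to a smooth positive factor, the Monge--Amp\`ere measure of the restriction. We use the comparison principle, and the solvability of the Dirichlet problem on a ball for continuous boundary data and bounded right side \cite{Figalli}. We also use the following consequence of Caffarelli's theorems \cite{Caf1,Caf2} and the Schauder estimates.

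\smallskip
\noindent{\bf (R)} {\em Suppose that $S_K=f\,du$, where $f$ is bounded between two positive constants. If $f(u)=F(u,h_K(u))$ on an open set $U$, with $F$ of class $C^\infty$, then $K$ is smooth on $U$.}

\medskip
\noindent{\bf The affine normal flow.}
Andrews \cite{Andrews} proved that for every convex body $K$ there is a unique smooth family of smooth bodies $K_t$, $0<t<T(K)$, with
\[
\partial_t h_{K_t}=-g_{K_t},
\]
which converges to $K_0=K$ as $t\to0$ and shrinks to a point as $t\to T(K)$. If $K$ is smooth, the family is smooth up to $t=0$. The flow preserves inclusions, and $(sK)_t=sK_{s^{-2\theta}t}$. Therefore $M_k\to K$ implies $(M_k)_t\to K_t$ for every $t<T(K)$.

Put $P=\frac m{n+1}H_{K_t}$. Differentiating \eqref{H} and using \eqref{Lap} gives $\partial_tg=Pg$ and the familiar evolution equations
\begin{equation}\label{evol}
\partial_t^2h=-Pg,\qquad
\partial_tP=\frac{\Delta P+\tr\big((W^{-1}W[g])^2\big)}{n+1}+P^2\ \ge\ \frac{\Delta P}{n+1}.
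\end{equation}

\section{Main results}

\subsection{Smooth bodies}

\begin{thm}\label{thm:smooth}
For a smooth convex body $K\subseteq\R^n$ the following are equivalent.

(i) $H_K\ge0$.

(ii) $IS_1(K)=\as(K)$.

(iii) $\as(L)<\as(K)$ for every convex body $L\subsetneq K$.
\end{thm}

No regularity of $L$ is assumed here. For smooth $L$ there is a local version, which also allows $L$ to lie outside $K$.

\begin{thm}\label{thm:comp}
Let $K$ and $L$ be smooth convex bodies, one of which contains the other. If $H_K\,(h_K-h_L)\ge0$ on $\S^{n-1}$, then $\as(L)\le\as(K)$.
\end{thm}

In particular, a part of $\partial K$ on which $H_K=0$ maximizes affine area under all one-sided smooth convex deformations supported in that part, however large. Calabi \cite{Calabi} proved that the second variation of such a hypersurface is negative if it is two-dimensional or a graph. Theorem \ref{thm:comp} needs neither assumption.

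\subsection{Arbitrary bodies}

\begin{thm}\label{thm:char}
For an arbitrary convex body $K\subseteq\R^n$ the following are equivalent.

(i) $K$ is maximal.

(ii) $K$ is a Hausdorff limit of smooth bodies of positive affine mean curvature.

(iii) The set $\{(x,t):0\le t<T(K),\ x\in K_t\}$ is convex, that is, $t\mapsto h_{K_t}(u)$ is concave for every $u$.
\end{thm}

The main step from (i) to (iii) is the following curvature estimate. For smooth $K$ with $H_K\geq0$ it follows from the maximum principle applied to $g_K/(h_K-h_M)$, a device that goes back to Tso \cite{Tso}. The point is that it holds for every maximal body.

\begin{prop}\label{prop:curv}
Let $K$ be maximal. Let $M$ be smooth and let $\lambda>0$ be such that $g_M\le\lambda(h_K-h_M)$. Then
\[
f_K\ge\big(\lambda(h_K-h_M)\big)^{-(n+1)}\quad\text{a.e.}
\]
\end{prop}

\begin{cor}\label{cor}
Let $E$ be an extremal body of an arbitrary convex body in $\R^n$.

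(i) For $0<t<T(E)$, the body $E_t$ has positive affine mean curvature and is its own unique extremal body.

(ii) If $rB_2^n\subseteq E$, then $f_E\ge(r/2)^{2n}\,h_E^{-(n+1)}$ almost everywhere.
\end{cor}

\subsection{Relation to bodies of elliptic type}

For $n=2$, the condition $H_K\ge0$ says that $K$ is of elliptic type. This is special to the plane.

\begin{prop}\label{prop:example}
For every $n\ge3$ there is a smooth maximal body in $\R^n$ that is not of elliptic type.
\end{prop}

\section{Proofs}

\subsection{The contact map}

Let $K$ be smooth on an open set $U$. For $u\in U$, $y\in\R^n$ and $v\in\S^{n-1}$ put
\[
p=p(u,y)=\langle\nu(u),x(u)-y\rangle,\qquad q=q(u,y,v)=\langle v,x(u)-y\rangle .
\]
If $p\ne0$, we define $Y=Y(u,y)\in u^\perp$ and $\tau$ by
\[
x(u)-y=p\,(\xi+Y),\qquad \tau(u,y)=\frac1p-\frac n2|Y|^2 .
\]
The level sets of $\tau(u,\cdot)$ are the quadrics mentioned in the introduction. If $pq>0$, we set
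\begin{equation}\label{Phi}
\Phi=\log|q|-n\log|p|,\qquad \C=-\frac{p}{n+1}\Hess\Phi .
\end{equation}
Unless stated otherwise, derivatives are taken in $u$, with $y$ and $v$ fixed. Note that $\nabla p=pY$.

Let $L$ be a convex body and $\varepsilon\in\{+1,-1\}$. We call $(u,y,v)$ a \emph{contact of sign} $\varepsilon$ if $y\in\partial L$, $v$ is an outer unit normal of $L$ at $y$, $\varepsilon p>0$, $\varepsilon q>0$, and $\nabla\Phi=0$. The last condition is the first of the two equations
\begin{equation}\label{crit}
\frac{\langle v,e\rangle}{q}=n\,G(Y,e)\quad(e\in u^\perp),\qquad
\frac{\langle v,\xi\rangle}{q}=\frac1p-n|Y|^2 .
\end{equation}
The second follows from the first, because $q=p\langle v,\xi+Y\rangle$.

\begin{lem}\label{lem:contact}
Let $(u,y,v)$ be a contact of sign $\varepsilon$.

(i) The point $y$ is the only maximum point of $\tau(u,\cdot)$ on $\{y'\in L:\varepsilon p(u,y')>0\}$. In particular, $u$ and $\varepsilon$ determine $y$ and $v$.

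(ii) $\tr\C=m\,(1-\theta H_K(u)\,p)$.
\end{lem}

\begin{proof}
(i) Let $y'$ be in this set, with coordinates $p',Y'$. Since $v$ is an outer normal at $y$, we have $p'\langle v,\xi+Y'\rangle=\langle v,x-y'\rangle\ge q$. We divide by $p'q>0$ and use \eqref{crit}. This gives
\begin{equation}\label{concave}
\frac1{p'}\le\frac1p+n\,G(Y,Y'-Y),
\end{equation}
that is, $\tau(u,y')\le\tau(u,y)-\frac n2|Y-Y'|^2$. If $\tau(u,y')=\tau(u,y)$, then $Y'=Y$, hence $p'=p$ and $y'=y$. Finally, \eqref{crit} determines $v/q$, and $q$ has sign $\varepsilon$.

(ii) By \eqref{structure}, $\Delta q=-m\langle v,\xi\rangle$ and
\[
\Delta p=\langle\Delta\nu,x-y\rangle+2m+\langle\nu,\Delta x\rangle=m-mHp .
\]
With \eqref{crit} and $m=n-1$ we obtain
\begin{align*}
\Delta\log|q|&=-\frac mp+mn|Y|^2-n^2|Y|^2=-\frac mp-n|Y|^2,\\
\Delta\log|p|&=\frac mp-mH-|Y|^2 .
\end{align*}
The terms with $|Y|^2$ cancel in $\Delta\Phi$, and $\Delta\Phi=-\frac{m(n+1)}{p}+nmH$.
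\end{proof}

Let $D_\varepsilon$ be the set of those $u\in U$ that belong to a contact $(u,y,v)$ of sign $\varepsilon$. By Lemma \ref{lem:contact}, we may regard $p$, $\C$ and $V(u)=v$ as functions on $D_\varepsilon$. Put
\[
\Gamma_\varepsilon=\{u\in D_\varepsilon:\ \C\ge0\}.
\]

\begin{lem}\label{lem:jac}
Let $L$ be smooth. Then $D_\varepsilon$ is open and $V$ is smooth. On $\Gamma_\varepsilon$ we have $1-\theta H_Kp\ge0$, and the Jacobian $J$ of $V$ with respect to the measures $A_K$ and $A_L$ satisfies
\begin{equation}\label{jac}
J\le\det\C\le(1-\theta H_Kp)^m .
\end{equation}
\end{lem}

\begin{proof}
Fix a contact $(u_0,y_0,v_0)$. We use the unimodular frame $e_1,\dots,e_m,\xi$ at $u_0$. As $q\ne0$, the line through $x(u_0)$ and $y_0$ is transversal to $\partial L$. So near $y_0$ we can parametrize $\partial L$ by $Y\in u_0^\perp$:
\[
y=x(u_0)-Z(Y),\qquad Z(Y)=\frac{\xi+Y}{\sigma(Y)},\qquad \sigma=\frac1{p(u_0,y)} .
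\]
The normal $v$ at $y$ annihilates $dZ$, which means that $\langle v,dY\rangle=q\,d\sigma$. Therefore
\[
\nabla\Phi(u_0,y,v)=D\sigma(Y)-nY ,
\]
where $D$ denotes differentiation in $Y$. By \eqref{concave}, the matrix $B=-D^2\sigma(Y_0)$ is positive semidefinite, so $nI+B$ is invertible. The implicit function theorem and Lemma \ref{lem:contact} (i) show that $D_\varepsilon$ is open and $V$ is smooth. They also show that the derivative at $u_0$ of the map $u\mapsto y$, in the coordinate $Y$, is
\[
(nI+B)^{-1}\Hess\Phi .
\]

Next we compute $A_L$ in this coordinate. Differentiating $\sigma Z=\xi+Y$ twice gives
\[
\big|\det(Z_1,\dots,Z_m,Z)\big|=|\sigma|^{-n},\qquad
Z_{ij}\equiv-\frac{\sigma_{ij}}{\sigma}Z\pmod{Z_1,\dots,Z_m}.
\]
Blaschke's formula for the affine area element now yields, at $Y_0$,
\[
dA_L=\Big|\det\big[\det(Z_1,\dots,Z_m,Z_{ij})\big]_{i,j}\Big|^{\frac1{n+1}}dY=|p|^m(\det B)^{\frac1{n+1}}\,dY .
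\]
Hence
\[
J=\frac{(\det B)^{\frac1{n+1}}}{\det(nI+B)}\,\big|\det(p\Hess\Phi)\big|\le|\det\C| ,
\]
because $n+b\ge(n+1)b^{\frac1{n+1}}$ for each eigenvalue $b$ of $B$. If $\C\ge0$, then $\tr\C\geq0$ and $\det\C\le(\tr\C/m)^m$. Lemma \ref{lem:contact} (ii) completes the proof.
\end{proof}

\begin{lem}\label{lem:inner}
Let $L\subseteq K$ be smooth bodies and $O=\{h_L<h_K\}$. Then
\[
A_L(O)\le\int_{O\cap\Gamma_{+1}}\det\C\,dA_K .
\]
\end{lem}

\begin{proof}
Let $v\in O$, and let $y$ be the point of $\partial L$ with normal $v$. Then $y$ is an interior point of $K$, since otherwise $v$ would be the normal of $K$ at $y$. Thus $p(\cdot,y)>0$ on $\S^{n-1}$, and $q/p^n$ attains a positive maximum at some $u$.

Then $(u,y,v)$ is a contact of sign $+1$ with $\C\ge0$. Moreover, $q>0$ gives $x(u)\notin L$, so $u\in O$. Hence $O\subseteq V(O\cap\Gamma_{+1})$. The area formula and \eqref{jac} give the claim.
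\end{proof}

\begin{lem}\label{lem:outer}
Let $L$ be smooth, and let $K\subseteq L$ be a convex body that is smooth on $O=\{h_K<h_L\}$. Suppose that $H_K\le-c$ on $O$, where $c\ge0$. Then
\[
\as(K)\ge\as(L)+\theta c\int_O\frac{h_L-h_K}{g_K}\,dA_L .
\]
\end{lem}

\begin{proof}
We take $U=O$ and put $\psi=h_L-h_K$. Let $v\in O$, and let $y$ be the point of $\partial L$ with normal $v$. The open set $O_y=\{u:h_K(u)<\langle u,y\rangle\}$ contains $v$. Its closure lies in $O$, because $\langle u,y\rangle<h_L(u)$ for $u\ne v$.

On $O_y$ we have $p<0$ and $q\le-\psi(v)<0$, and $p$ vanishes on $\partial O_y$. Thus $|p|^n/|q|$ attains its maximum over $O_y$ at some $u$. This is a minimum of $\Phi$, so $u\in\Gamma_{-1}$ and $V(u)=v$. At the point $v\in O_y$ we have $|p|=\psi(v)/g_K(v)$, and $|q|$ takes its smallest possible value $\psi(v)$. Therefore $|p(u,y)|\ge\psi(v)/g_K(v)$.

On $\Gamma_{-1}$, \eqref{jac} gives $J\le1-\theta c|p|$, and hence $J\,(1+\theta c|p|)\le1$. By the area formula,
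\[
A_K(O)\ge\int_{\Gamma_{-1}}(1+\theta c|p|)\,J\,dA_K\ge\int_O\Big(1+\theta c\,\frac{\psi}{g_K}\Big)\,dA_L .
\]
Outside $O$ the measures $A_K$ and $A_L$ agree.
\end{proof}

\subsection{Smooth bodies}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Suppose that $L\subseteq K$. Then $H_K\ge0$ on $O=\{h_L<h_K\}$. Lemma \ref{lem:inner} and \eqref{jac} give $A_L(O)\le A_K(O)$, and the two measures agree outside $O$. If $K\subseteq L$, apply Lemma \ref{lem:outer} with $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Clearly (iii) implies (ii). For a smooth function $\psi$, integration by parts gives
\[
\frac{d}{ds}\Big|_{s=0}\int\det\big(W[h_K+s\psi]\big)^\theta du=m\theta\int\psi\,H_Kf_K\,du .
\]
Taking $\psi\le0$ shows that (ii) implies (i). Conversely, (i) implies (ii) by Theorem \ref{thm:comp} and \eqref{approx}.

It remains to assume (i), and to show that a convex body $L\subseteq K$ with $\as(L)=\as(K)$ equals $K$. For $n=2$ this follows from (ii) and B\'ar\'any's uniqueness theorem \cite{Barany97}. Let $n\ge3$, and suppose that $O=\{h_L<h_K\}$ is not empty.

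\smallskip
\emph{Step 1: every $u\in O$ belongs to a contact of sign $+1$ with $\C=I$, and $H_K=0$ on $O$.}
Choose smooth bodies $L_k\to L$ in the interior of $K$ with $\liminf\as(L_k)\ge\as(L)$. Let $\Gamma^k$, $\C_k$, $p_k$ be the objects of sign $+1$ for the pair $K,L_k$. By Lemma \ref{lem:inner},
\[
\as(L_k)\le\int_{\Gamma^k}\det\C_k\,dA_K ,
\]
while $\det\C_k\le1$ on $\Gamma^k$. So along a subsequence, almost every $u$ lies in $\Gamma^k$ for all large $k$, and $\det\C_k(u)\to1$. Since $\C_k\geq0$ and $\tr\C_k=m(1-\theta H_Kp_k)\le m$, it follows that $\C_k(u)\to I$ and $H_K(u)p_k(u)\to0$.

For $u\in O$ and $y\in L$ we have $p(u,y)\ge(h_K-h_L)(u)/g_K(u)>0$. By \eqref{crit}, a limit of contacts along which $p$ stays away from $0$ is again a contact. Compactness now proves the claim for almost every $u\in O$, and then for every $u\in O$.

\smallskip
\emph{Step 2: $|Y|$ is bounded at these contacts.}
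Below, $C$ denotes constants that depend only on $K$. Since $\langle\nu,\Hess x\rangle=-G$, the tensor $\Hess x+G\xi$ takes values in $u^\perp$. With \eqref{crit} we get
\[
\frac{\Hess q}{q}=-\frac{\langle v,\xi\rangle}{q}\,G+O(|Y|),\qquad
\frac{\Hess p}{p}=\frac Gp+\langle\Hess\nu,\xi+Y\rangle .
\]
Therefore, modulo multiples of $G$,
\[
\Hess\Phi\equiv-n(n-1)\,Y\otimes Y+O(1+|Y|).
\]
The trace-free part of the left side vanishes, because $\C=I$. As $m\ge2$, we obtain $|Y|^2\le C(1+|Y|)$, and so $|Y|\le C$.

\smallskip
\emph{Step 3.}
The function $\omega(u)=\max_{y\in L}\tau(u,y)$ is locally Lipschitz on $O$. By Lemma \ref{lem:contact} (i), the maximum is attained at the point $y$ of the contact from Step 1. Where $\omega$ is differentiable,
\[
\nabla\omega=\nabla\tau=-\frac Yp-\frac np\,(\Hess p)\,Y+n|Y|^2Y .
\]
By Step 2, $|\nabla\omega|\le C/p\le C(1+|\omega|)$. Hence $\omega$ stays bounded along every geodesic arc in $O$.

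Suppose that $O\ne\S^{n-1}$, and take such an arc that ends at a point $u_0\notin O$. Then $x_0=x(u_0)\in L$. Let $z$ be an interior point of $L$, and put $y_\delta=x_0+\delta(z-x_0)$. Then
\[
\liminf_{u\to u_0}\omega(u)\ge\tau(u_0,y_\delta)=\frac1{\delta\,p(u_0,z)}-\frac n2|Y(u_0,z)|^2 .
\]
The right side tends to infinity as $\delta\to0$, a contradiction. So $O=\S^{n-1}$. But then $H_K\equiv0$ by Step 1, contrary to \eqref{somewhere}.
\end{proof}

\subsection{Arbitrary bodies}

The next lemma shows that a maximal body inherits a curvature bound from suitable bodies inside it.

\begin{lem}\label{lem:test}
Let $K$ be maximal, let $M$ be smooth and let $\lambda>0$. For $s>h_M(u)$ put
\[
F(u,s)=\big(\lambda(s-h_M(u))\big)^{-(n+1)} .
\]
Suppose that there is a convex body $Q_0\subseteq K$ with
\begin{equation}\label{sub}
\lambda(h_{Q_0}-h_M)>g_M\qquad\text{and}\qquad f_{Q_0}\ge F(\cdot,h_{Q_0})\ \text{ a.e.}
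\end{equation}
Then $f_K\ge F(\cdot,h_K)$ almost everywhere.
\end{lem}

\begin{proof}
Choose smooth bodies $K_k\supseteq K$ that converge to $K$ and satisfy \eqref{approx}. Consider the convex bodies $Q$ with
\[
Q_0\subseteq Q\subseteq K_k,\qquad S_Q\ge F(\cdot,h_Q)\,du .
\]
They form a nonempty compact family, since $S_Q$ depends weakly continuously on $Q$. Let $Q_k$ maximize $\int h_Q\,du$ in this family, and put $O_k=\{h_{Q_k}<h_{K_k}\}$.

We claim that $S_{Q_k}=F(\cdot,h_{Q_k})\,du$ on $O_k$. Work in a chart, and let $D$ be a ball around a point of $O_k$, so small that $\max_{\overline D}h_{Q_k}<\min_{\overline D}h_{K_k}$. Let $w$ be the convex function on $\overline D$ that has boundary values $h_{Q_k}$ and whose Monge--Amp\`ere measure corresponds to $F(\cdot,h_{Q_k})\,du$. Then $h_{Q_k}\le w$ by the comparison principle, and $w<h_{K_k}$ by convexity.

Replace $h_{Q_k}$ by $w$ on $D$. The new function is convex, because at points of $\partial D$ it is supported by the supporting affine functions of $h_{Q_k}$. Since $F$ decreases in $s$, it is the support function of a member of the family. Hence $w=h_{Q_k}$, which proves the claim.

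For $u\notin O_k$, the bodies $Q_k$ and $K_k$ have the same single boundary point with normal $u$. So $S_{Q_k}=S_{K_k}$ outside $O_k$. By (R), $Q_k$ is smooth on $O_k$. There we have
\[
g_{Q_k}=\lambda(h_{Q_k}-h_M)\ge(1+c_0)\,g_M ,
\]
where $c_0>0$ comes from \eqref{sub} and does not depend on $k$. The arithmetic-geometric mean inequality gives, on $O_k$,
\[
H_{Q_k}=\lambda\Big(1-\frac1m\tr\big(W_{Q_k}^{-1}W_M\big)\Big)
\le\lambda\Big(1-\Big(\frac{g_{Q_k}}{g_M}\Big)^{\frac{n+1}{m}}\Big)\le-\lambda c_0 .
\]
The functions $g_{Q_k}$ are uniformly bounded on $O_k$. By Lemma \ref{lem:outer} there is $c_1>0$, independent of $k$, such that
\[
\as(Q_k)\ge\as(K_k)+c_1\int(h_{K_k}-h_{Q_k})\,f_{K_k}^\theta\,du .
\]

Now $\limsup\as(Q_k)\le\as(K)$, since $K$ is maximal and $Q_k$ lies in a dilate of $K$ whose factor tends to $1$. Pass to a subsequence with $Q_k\to Q$. Then $Q\subseteq K$ and $f_Q\ge F(\cdot,h_Q)>0$ almost everywhere. By \eqref{approx} and Fatou's lemma,
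\[
\int(h_K-h_Q)\,f_K^\theta\,du=0 .
\]
Thus $h_Q=h_K$, and hence $f_Q=f_K$, almost everywhere on $\{f_K>0\}$. It follows that
\[
\as(K)\ge\as(Q)=\as(K)+\int_{\{f_K=0\}}f_Q^\theta\,du .
\]
So $\{f_K=0\}$ is a null set. Hence $Q=K$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv}]
Put $a=h_K-h_M>0$. By \eqref{super}, the body $Q_0=\frac12(K+M)$ satisfies \eqref{sub} if $\lambda$ is replaced by a sufficiently large number. By Lemma \ref{lem:test}, there is therefore a least $\Lambda\in(0,\infty)$ with
\[
f_K\ge(\Lambda a)^{-(n+1)}\quad\text{a.e.}
\]
Suppose that $\Lambda>\lambda$, and fix $u_0\in\S^{n-1}$. An ellipsoid $Z\subseteq K$ that is very thin in direction $u_0$ has $f_Z(u_0)$ as large as we please. So we can choose it such that the continuous function
\[
b=\frac{m\,a}{n+1}\Big(\big(f_Z\,(\Lambda a)^{n+1}\big)^{1/m}-1\Big)-(h_K-h_Z)
\]
is positive at $u_0$. Take a smooth function $\chi<b$ with $\chi(u_0)>0$. For small $s>0$, define a smooth body $M^s$ and a body $Q^s\subseteq K$ by
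\[
h_{M^s}=h_M+s\chi,\qquad Q^s=(1-s)K+sZ .
\]
By \eqref{super}, almost everywhere,
\[
f_{Q^s}^{1/m}\ge(\Lambda a)^{-\frac{n+1}m}\Big(1+s\,\frac{n+1}{m}\cdot\frac{b+h_K-h_Z}{a}\Big).
\]
On the other hand, uniformly on the sphere,
\[
\big(\Lambda(h_{Q^s}-h_{M^s})\big)^{-\frac{n+1}m}
=(\Lambda a)^{-\frac{n+1}m}\Big(1+s\,\frac{n+1}{m}\cdot\frac{\chi+h_K-h_Z}{a}+O(s^2)\Big).
\]
So for small $s$ the second condition in \eqref{sub} holds for $Q^s$, $M^s$ and $\Lambda$. The first holds as well, because $\Lambda a>g_M$. Lemma \ref{lem:test} gives
\[
f_K\ge\big(\Lambda(a-s\chi)\big)^{-(n+1)}\quad\text{a.e.}
\]
Thus $\Lambda$ can be lowered on a neighborhood of $u_0$. By compactness it can be lowered on the whole sphere, a contradiction.
\end{proof}

\begin{lem}\label{lem:resolvent}
If $K$ is maximal, then there are smooth bodies $M_j\to K$ with $\liminf_j\min H_{M_j}\ge0$.
\end{lem}

\begin{proof}
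We take one implicit time step of the affine normal flow. Assume that the origin is an interior point of $K$. Let $K_k=K^{(k)}$ be the bodies from \eqref{moll}, and fix a large $\lambda$. Among the compact convex sets $M\subseteq K_k$, maximize
\[
\mathcal F(M)=|M|-\frac1{n\lambda^{n+1}}\int(h_{K_k}-h_M)^{-n}\,du .
\]
By Fatou's lemma $\mathcal F$ is upper semicontinuous, so a maximizer $M_k$ exists. Comparison with $(1-\frac1\lambda)K_k$ gives
\begin{equation}\label{vol}
|M_k|\ge\mathcal F(M_k)\ge|K_k|-C/\lambda ,
\end{equation}
where $C$ is independent of $k$ and $\lambda$. In particular, $M_k$ is a body. The function $h_{K_k}-h_{M_k}$ is Lipschitz and $n>m$. As the integral is finite, this function has no zero.

For continuous $\psi$ and small $|s|$, the Wulff shape of $h_{M_k}+s\psi$ is therefore a competitor. Its support function is at most $h_{M_k}+s\psi$. By Aleksandrov's variational lemma \cite[Section 7.5]{SchneiderBook}, its volume has derivative $\int\psi\,dS_{M_k}$ at $s=0$. It follows that
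\[
S_{M_k}=\big(\lambda(h_{K_k}-h_{M_k})\big)^{-(n+1)}du .
\]
By (R), $M_k$ is smooth, and $g_k:=g_{M_k}=\lambda(h_{K_k}-h_{M_k})$.

For fixed $\lambda$, the functions $g_k$ are uniformly Lipschitz. The integrals $\int g_k^{-(n+1)}du$ are the surface areas of the $M_k$, so they are bounded. Since $n+1>m$, the $g_k$ have a common positive lower bound. Consequently $\lambda(h_K-h_{M_k})/g_k\to1$ uniformly as $k\to\infty$.

Proposition \ref{prop:curv}, applied to $M_k$ with the constant $(1+o(1))\lambda$, shows that $f_K\ge(1-o(1))f_{M_k}$ almost everywhere. The functions $f_{M_k}$ are equicontinuous and bounded away from zero. So \eqref{moll} gives $f_{K_k}\ge(1-o(1))f_{M_k}$ everywhere, with $o(1)$ uniform on the sphere. Hence
\[
H_{M_k}=\lambda\Big(\frac1m\tr\big(W_{M_k}^{-1}W_{K_k}\big)-1\Big)
\ge\lambda\Big(\Big(\frac{f_{K_k}}{f_{M_k}}\Big)^{1/m}-1\Big)\ge-o(1).
\]
Now let $\lambda\to\infty$, and choose $k$ large in terms of $\lambda$. By \eqref{vol}, the resulting bodies converge to $K$.
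\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
(ii) $\Rightarrow$ (i). Assume that the origin is an interior point of $K$. Let $M_j\to K$ be smooth with $H_{M_j}>0$, and let $L\subseteq K$. If $0<s<1$, then $sL\subseteq M_j$ for large $j$. By Theorem \ref{thm:smooth} and upper semicontinuity,
\[
s^{m\theta}\as(L)\le\limsup_j\as(M_j)\le\as(K).
\]
Let $s\to1$.

(i) $\Rightarrow$ (iii). By Lemma \ref{lem:resolvent} there are smooth bodies $M_j\to K$ with $H_{M_j}\ge-\delta_j$, where $\delta_j\downarrow0$. By \eqref{evol} and the maximum principle, $P\ge-\delta_j$ along the whole flow of $M_j$. Thus $h_j(u,t)=h_{(M_j)_t}(u)$ satisfies
\[
\partial_t^2h_j+\delta_j\,\partial_th_j\le0 .
\]
The functions $h_j$ converge boundedly to $h_{K_t}(u)$ for $t<T(K)$. The inequality passes to the limit in the sense of distributions, so $t\mapsto h_{K_t}(u)$ is concave.

(iii) $\Rightarrow$ (ii). By \eqref{evol}, $P\ge0$ for $0<t<T(K)$. If $P$ vanished at some point at a time $t>0$, the strong maximum principle would give $H_{K_t}\equiv0$, contrary to \eqref{somewhere}. So $H_{K_t}>0$ for all $t>0$, and $K_t\to K$ as $t\to0$.
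\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The body $E$ is maximal. The preceding proof shows that $H_{E_t}>0$, and Theorem \ref{thm:smooth} gives the rest of (i). For (ii), apply Proposition \ref{prop:curv} with $M=\frac r2B_2^n$ and $\lambda=(r/2)^{-2\theta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
For $0<s<1$ let $g_s(u)=1-su_1^2$. By Minkowski's theorem and (R), there is a unique origin-symmetric smooth body $K(s)$ with $g_{K(s)}=g_s$. By the interior estimates of \cite{Caf1,Caf2}, $W_{K(s)}$ depends continuously on $s$. The eigenvalues of $W[g_s]$ are
\[
1-2s+3su_1^2\quad\text{(once)},\qquad 1+su_1^2\quad\text{($n-2$ times)} .
\]
For $s=\frac12$ and $n\ge3$, the matrix $W[g_s]$ is everywhere positive semidefinite and nonzero. Hence $H_{K(1/2)}>0$, and $H_{K(s)}>0$ also for $s$ slightly larger than $\frac12$. For such $s$, the body $K(s)$ is maximal by Theorem \ref{thm:smooth}. It is not of elliptic type, because the first eigenvalue is negative where $u_1=0$.
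\end{proof}

\end{document}
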